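\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{natbib}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}

\title{Unirationality of the Hurwitz Spaces of Degree Six Covers of \(\mathbb{P}^1\)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove that the Hurwitz space of degree six covers of \(\mathbb{P}^1\) is unirational in every genus. This was known only for finitely many genera, the largest being 45. We show that in genus at least 24, the general such cover is a linear section of a family of Segre fourfolds built from a rank three bundle on a hyperelliptic curve. It follows that the locus of hexagonal curves in \(\mathcal{M}_g\) is unirational.
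\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Hurwitz space $\cH_{g,d}$ parametrizes simply branched covers $C \to \bP^1$ of degree $d$, where $C$ is a smooth connected curve of genus $g$. It is an irreducible variety of dimension $2g+2d-2$. To ask whether it is unirational is to ask whether the general such cover can be written down by equations in free parameters. In this paper, we will show that $\cH_{g,6}$ is unirational for every $g$ (theorem \ref{main}).

For $d \leq 5$, the spaces $\cH_{g,d}$ are all unirational. This goes back to \citep{petri} and \citep{segre}; see \citep{ac} and \citep{schreyer} for modern proofs. The reason is that covers of degree at most five have structure theorems, which describe them by sections of vector bundles on the base (\citep{miranda}, \citep{ce}, \citep{casnati2}). These come from the structure theorems for Gorenstein ideals of codimension at most three. A cover of degree six is a Gorenstein subscheme of codimension four in a $\bP^4$-bundle, and in codimension four no such parametrization is available.

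In degree six, Arbarello and Cornalba treated several small genera in \citep{ac}. The best result so far is due to Geiss, who used liaison in $\bP^1 \times \bP^2$ and computer algebra to show in \citep{geiss} that $\cH_{g,6}$ is unirational for $5 \leq g \leq 28$ and for $g=30,31,33,35,36,40,45$. Schreyer and Tanturri ask in \citep{st} whether the genera for which $\cH_{g,6}$ is unirational are bounded. Our theorem answers this question. It also shows that the locus of hexagonal curves in $\cM_g$, which has dimension $2g+7$ for $g \geq 10$, is unirational. The recent paper \citep{covering} records the pentagonal locus, of dimension $2g+5$, as the largest uniruled subvariety of $\cM_g$ known from a construction which works in all genera. For results on the Kodaira dimension of Hurwitz spaces when $d$ is large compared to $g$, see \citep{fm}.

Six general points of $\bP^4$ form a linear section of the Segre fourfold $\bP^2 \times \bP^2 \subset \bP^8$, and their images in the two planes are Gale transforms of each other (\citep{coble}, \citep{ep}). In \citep{casnati4}, Casnati used this to construct covers of degree six from a pair of rank three bundles on the base. The point of our construction is to let the monodromy exchange the two factors of $\bP^2 \times \bP^2$. The pair of bundles on $\bP^1$ is then replaced by a single bundle $B$ of rank three on a hyperelliptic curve $D$, and the Segre fourfold becomes the variety of hermitian matrices of rank one. Fibrations of this kind also occur in the study of families of sextic del Pezzo surfaces (\citep{fukuoka}, \citep{kuznetsov}).

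Both $D$ and $B$ have moduli, and there are just enough of them. For example, suppose that $D$ has $2l$ branch points and that the bundle of hermitian matrices is trivial. There are $2l$ parameters for $D$, there are $8(l-2)$ for $\bP(B)$, and there are $20$ for a $\bP^4$ in $\bP^8$. The total is $10l+4$, and the resulting covers have genus $5l-5$, so they lie in a Hurwitz space of dimension $10l$. Much of this paper is devoted to showing that these parameters really do fill up the Hurwitz space, and to adjusting the construction to the other residues of $g$ modulo 5. The main step is in section \ref{deformations}, where we use a hermitian form of Gale duality to show that the obstructions to deforming our data along with the cover lie in the first cohomology of an explicit bundle of rank four on $\bP^1$.

Our argument applies to every $g \geq 24$ and uses no computer calculation. For the smaller genera we quote the earlier results.

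\section{Preliminaries on Covers}

We work over $\C$, and $\C[\epsilon]$ will denote the dual numbers. On a scheme over $\bP^1$, a twist $(j)$ always means the twist by the pullback of $\cO_{\bP^1}(j)$. If $J$ is a vector bundle, then $J_x$ is its fiber at $x$, and $\bP(J)$ is the bundle of lines in $J$.

\begin{defn}
A cover is a finite flat map $\phi:C \to \bP^1$ of degree six such that $C$ is a local complete intersection. It is simply branched if $C$ is smooth and connected and the branch divisor is reduced.
\end{defn}

Isomorphisms and deformations of covers are always taken over $\bP^1$. The simply branched covers of genus $g$ have a fine moduli space $\cH_{g,6}$, which is smooth and irreducible of dimension $2g+10$ (\citep{fulton}).

The relative dualizing sheaf $\omega_\phi$ of a cover is a line bundle, and $\phi_*\omega_\phi$ is dual to $\phi_*\cO_C$. Evaluation at $1$ gives a surjection
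\[ \tr:\phi_*\omega_\phi \to \cO_{\bP^1}. \]
Its kernel is a bundle $E$ of rank five, whose formation commutes with base change. The arithmetic genus of $C$ is $\deg E-5$, and $C$ is connected if all the summands of $E$ have positive degree.

We will use the following criterion for a family of covers to contain the general one.

\begin{lem}\label{criterion}
Let $Q$ be a smooth irreducible variety, and let $\cC \to Q \times \bP^1$ be a flat family of connected, generically \'etale covers of arithmetic genus $g$. Suppose that for each $q \in Q$, every first order deformation of the cover $\cC_q \to \bP^1$ is induced by a tangent vector to $Q$ at $q$. Then the general member of the family is simply branched, and the rational map $Q \dashrightarrow \cH_{g,6}$ is dominant.
\end{lem}
\begin{proof}
Near a point $p \in \cC_q$, we can define $\cC$ in $Q \times \bP^1 \times \bA^n$ by $n$ equations $f_1,\ldots,f_n$. Let $T^1_p$ be the cokernel, over the local ring of $\cC_q$ at $p$, of the matrix of partial derivatives of the $f_i$ along $\bA^n$. Since the cover is generically \'etale, its space of first order deformations is the direct sum of the $T^1_p$. A tangent vector to $Q$ is sent to the class of the corresponding derivative of $(f_1,\ldots,f_n)$. The hypothesis therefore implies that the $df_i$ are independent at $p$. This shows that $\cC$ is smooth, so $\cC_q$ is smooth for general $q$.

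A cover with smooth source has a smooth universal deformation space (\citep{horikawa}). It is the product, over the ramification points, of the families of polynomials $t^e+c_2t^{e-2}+\cdots+c_e$, and its general member is simply branched. By hypothesis, the germ of $Q$ at a general point maps submersively to this space. The family thus contains all the covers in a nonempty analytic open subset of $\cH_{g,6}$, which is irreducible.
\end{proof}

\section{Hermitian Forms and Segre Fourfolds}\label{segresection}

In this section, we will construct the varieties in which our covers will lie. Let $\pi:D \to \bP^1$ be a double cover branched over $2l$ distinct points, so that $D$ has genus $l-1$ and $\pi_*\cO_D=\cO \oplus \cO(-l)$. Let $\iota$ be its involution, and let $y$ be the anti-invariant section of $\cO_D(l)$ which vanishes at the ramification points. In a local trivialization, $y^2$ is an equation for the branch divisor of $\pi$. We write $\bar f$ for $\iota^*f$. For a matrix $N$, we write $N^*$ for $\bar N^t$, and we call $N$ hermitian if $N^*=N$ and anti-hermitian if $N^*=-N$.

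Let $B$ be a bundle of rank three and degree $l-m$ on $D$. It is trivial over the preimage of any small open subset of $\bP^1$. In a trivialization, a section of $\pi_*(B \otimes \iota^*B)$ is a $3 \times 3$ matrix $N$, and a change of trivialization acts by $N \mapsto \gamma N\gamma^*$.

\begin{defn}
We let $J \subset \pi_*(B \otimes \iota^*B)$ be the rank nine bundle of hermitian matrices, and we let $V=J^\vee$.
\end{defn}

A local section of $J$ has the form $S+y\Omega$, where $S$ is symmetric, $\Omega$ is skew, and both have entries in $\cO_{\bP^1}$. Using the pairing $\Tr(NN')$, we can think of the local sections of $V$ as the hermitian matrices $S+y^{-1}\Omega$.

\begin{lem}
The degree of $V$ is $3m$.
\end{lem}
\begin{proof}
The bundle $\pi_*(B \otimes \iota^*B)$ has degree $6(l-m)-9l$. It is the direct sum of $J$ and the bundle $J^-$ of anti-hermitian matrices $\Omega+yS$. Multiplication by $y$ embeds $J(-l)$ in $J^-$, with a cokernel of length three at each branch point. This gives $\deg J^-=\deg J-3l$, and so $\deg J=-3m$.
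\end{proof}

For a scheme $T$ over $\bP^1$, we write $T'=T \times_{\bP^1} D$, and we write $\Nm$ for the norm of a line bundle from $T'$ to $T$. Let $X \to \bP^1$ be the Weil restriction of $\bP(B) \to D$. A $T$-point of $X$ is a line bundle $L$ on $T'$ together with a nowhere vanishing section $z$ of $B \otimes L$. Locally, $z=a+yb$ is a column vector, and
\begin{equation}\label{zz}
zz^*=(aa^t-y^2bb^t)+y(ba^t-ab^t)
\end{equation}
is a nowhere vanishing section of $J \otimes \Nm L$. We get a map $X \to \bP(J)$. If $\xi$ is the dual of the tautological line bundle on $\bP(J)$, then $\xi$ pulls back to $\Nm L$.

For each branch point $x$ of $\pi$, the equation $S=0$ defines a plane $\Pi_x \subset \bP(J_x)$, which does not depend on the trivialization. Let $\Pi$ be the union of these planes.

\begin{lem}\label{embedding}
The variety $X$ is smooth of relative dimension four over $\bP^1$, and the map above is a closed embedding of $X$ in $\bP(J) \setminus \Pi$. We have $\omega_{X/\bP^1} \cong \xi^{-3}(l+m)$.
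\end{lem}
\begin{proof}
Away from the branch points, the map is \'etale locally the Segre embedding. Over a branch point, \eqref{zz} shows that the image misses $\Pi$. A point outside $\Pi$ has $S_{11} \neq 0$ in a suitable trivialization. Since $S_{11}=z_1\bar z_1$, the preimage of this chart is the locus where $z_1$ is a unit. Normalizing $z_1=1$, we see that it is an affine four-space over the base with coordinates $a_2,a_3,b_2,b_3$. These coordinates are among the entries of $S$ and $\Omega$, so the preimage is embedded as a graph.

The relative tangent bundle of $X$ is the pushforward from $X'$ of the pullback of $T_{\bP(B)/D}$, which has rank two and determinant $L^3 \otimes \det B$. The determinant of the pushforward is $\Nm(L^3 \otimes \det B)(-2l)=\xi^3(-l-m)$.
\end{proof}

Let $\overline X_x$ be the closure of the fiber $X_x$ in $\bP(J_x) \cong \bP^8$.

\begin{lem}\label{fibers}
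For each $x \in \bP^1$, the variety $\overline X_x$ is an irreducible, nondegenerate, arithmetically Cohen-Macaulay fourfold of degree six, and it contains no linear $\bP^3$. If $x$ is a branch point of $\pi$, then $\overline X_x=X_x \cup \Pi_x$.
\end{lem}
\begin{proof}
If $x$ is not a branch point, then $\overline X_x=X_x$ is the Segre fourfold, and all of this is well known. If $x$ is a branch point, then by \eqref{zz} the points of $X_x$ have coordinates $(aa^t,w)$, where $a \neq 0$ and $w=a \times b$ is any vector with $a \cdot w=0$. So $\overline X_x$ is the hypersurface $a \cdot w=0$ in $\bP(1,1,1,2,2,2)$, embedded by $\cO(2)$. It has degree six, and it is the union of $X_x$ and the plane $a=0$. Its homogeneous coordinate ring is the ring of invariants of $\C[a,w]/(a \cdot w)$ under $a \mapsto -a$, so it is Cohen-Macaulay. Projection from $\Pi_x$ sends $X_x$ to the Veronese surface, with two-dimensional fibers. Since the Veronese surface contains no lines, $\overline X_x$ contains no $\bP^3$.
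\end{proof}

Tensoring $B$ with a line bundle of degree zero does not change $X \subset \bP(J)$, because the norm of such a line bundle is trivial. We also note that the constructions of this section make sense for families of pairs $(D,B)$, and that they commute with base change.

\section{The Bundles of Hermitian Forms are Balanced}

In this section, we will find the splitting type of $V$ when $B$ is general. The argument is of Petri type. We will need the following result of \citep{lange}: if $B$ is a general stable bundle of rank three on a curve of genus $h \geq 2$, then every line subbundle $M \subset B$ satisfies
\[ \deg B-3\deg M \geq 2(h-1). \]

\begin{prop}\label{balanced}
Let $l \geq 5$ and $m \in \{0,1,2\}$, and let $B$ be a general stable bundle of rank three and degree $l-m$ on $D$. Then
\[ V \cong \cO(1)^{3m} \oplus \cO^{9-3m}. \]
If $m=2$, then for each branch point $x$ of $\pi$, there is a section of $V(-1)$ whose value at $x$ does not vanish identically on $\Pi_x$.
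\end{prop}
\begin{proof}
By Lange's inequality, a line subbundle $M \subset B$ has $3\deg M \leq 4-l-m<0$. The line subbundles of $B^\vee$ also have negative degree, since $B^\vee$ is stable of negative degree.

If $p \in D$ is the ramification point over $x$, let $J^x$ be the bundle of hermitian matrices in $\pi_*(B \otimes \iota^*B \otimes \cO_D(p))$. It is obtained from $J$ by allowing $\Omega$ a simple pole at $x$. Its degree is $3-3m$, and its dual is the sheaf of sections of $V$ whose value at $x$ vanishes on $\Pi_x$. Let $G$ be either $J$ or $J^x$, and let $j$ be $-1$ or $0$. We claim that $H^0(G(j))$ and $H^1(G(j))$ cannot both be nonzero.

Suppose that they are. By Serre duality, we have nonzero sections $s$ of $G(j)$ and $s'$ of $G^\vee(-j-2)$. Since $B$ is general, $h^0(G(j))$ is locally constant on the smooth deformation space of $B$, so $s$ extends to every first order deformation of $B$. The obstruction to extending $s$ is given by the map on $H^1$ induced by
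\[ \pi_*\End B \to G(j), \qquad \theta \mapsto \theta s+s\theta^*. \]
Composing with $s'$, we get a map $\pi_*\End B \to \cO(-2)$ which is zero on $H^1$, and is therefore zero by Serre duality. This map sends $\theta$ to the sum of $\Tr(\theta ss')$ and its conjugate. The trace form of the extension $\C(D)/\C(\bP^1)$ is nondegenerate, so $ss'=0$. Since $s$ and $s'$ are nonzero $3 \times 3$ matrices, one of them has rank one over $\C(D)$.

If $s$ has rank one, then its image determines a line subbundle $M \subset B$. For a local generator $v$ of $M$, the matrix $vv^*$ is a nowhere vanishing section of $G$ by \eqref{zz}. So $\Nm M$ is a subbundle of $G$, and $s$ is a section of $(\Nm M)(j)$. This line bundle has degree $\deg M+j<0$, a contradiction. If $s'$ has rank one, then in the same way it is a section of $(\Nm M)(-j-2)$ for a line subbundle $M \subset B^\vee$, which is again impossible. This proves the claim.

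Since $\chi(J(-1))=-3m \leq 0$ and $\chi(J)=9-3m>0$, the claim gives $H^0(J(-1))=0$ and $H^1(J)=0$. All the summands of $J$ thus have degree $0$ or $-1$, which proves the first statement. If $m=2$, then $\chi(J^x(-1))=-3$, so the claim and Serre duality give $h^0((J^x)^\vee(-1))=3$. The second statement follows because $h^0(V(-1))=6$.
\end{proof}

\section{Linear Sections}\label{sections}

We will now cut $X$ down to a curve using a map $F \to V$, where $F$ is a bundle of rank four on $\bP^1$. There will be five choices of $m$ and $F$, one for each residue of the genus modulo 5. In each case we put
\[ k=l+m-\deg F, \qquad g=5k+3m-\deg F-5, \qquad \cK=F^\vee(l-k). \]
The choices are as follows.
\[
\begin{array}{c|c|c|c|c}
m & F & k & g & \cK \\ \hline
0 & \cO^4 & l & 5l-5 & \cO^4 \\
0 & \cO^3 \oplus \cO(-1) & l+1 & 5l+1 & \cO(-1)^3 \oplus \cO \\
1 & \cO(1) \oplus \cO^3 & l & 5l-3 & \cO(-1) \oplus \cO^3 \\
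1 & \cO^4 & l+1 & 5l+3 & \cO(-1)^4 \\
2 & \cO(1)^2 \oplus \cO^2 & l & 5l-1 & \cO(-1)^2 \oplus \cO^2
\end{array}
\]
From now on, we fix $l \geq 5$ and a row of this table. Every $g \geq 24$ occurs in this way. In every row we have $H^1(\cK)=0$ and $H^1(\End F)=0$.

\begin{defn}
Given a map $F \to V$, let $Z_x \subset \overline X_x$ be the common zero scheme of the linear forms in the image of $F_x$. We call the triple $(D,B,F \to V)$ admissible if $V \cong \cO(1)^{3m} \oplus \cO^{9-3m}$, each $Z_x$ is finite and contained in $X_x$, and some $Z_x$ is reduced.
\end{defn}

This is an open condition in families. Since the $Z_x$ are finite, the map $F \to V$ in an admissible triple is the inclusion of a subbundle.

\begin{prop}\label{existence}
If $B$ is as in proposition \ref{balanced}, then a general map $F \to V$ gives an admissible triple.
\end{prop}
\begin{proof}
Let $n$ be the number of summands of $F$ of degree one, and let $W=\cO(1)^{3m} \subset V$. If $n>0$, then $n=m$. The restriction of a map $F \to V$ to the point $x$ is a list of four linear forms $(f_1,\ldots,f_4)$, and this defines a linear surjection from the space of maps onto $W_x^n \times V_x^{4-n}$.

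We first show that the lists for which $Z_x$ is infinite have codimension at least two. For such a list, there is a first $i$ such that $f_i$ vanishes on a component $Y$ of the zero locus of $f_1,\ldots,f_{i-1}$ in $\overline X_x$. Here $Y$ has dimension $5-i \geq 1$. If $i>n$, then $f_i$ ranges over $V_x$, and $Y$ imposes at least two conditions on it. If $i=1 \leq n$, then $f_1=0$, which is at least three conditions. If $i=2=n$, then $Y$ is a threefold which spans at least a $\bP^4$, by lemma \ref{fibers}. The forms vanishing on $Y$ then have dimension at most four, while $W_x$ has dimension six. This proves the bound on the codimension. As $x$ moves in a one-dimensional family, all the $Z_x$ are finite for a general map.

Next, let $x$ be a branch point of $\pi$. If $n \leq 1$, then the general forms $f_2,f_3,f_4$ have no common zero on the plane $\Pi_x$. If $n=2$, then $f_1$ cuts out a line in $\Pi_x$ by proposition \ref{balanced}, and $f_3,f_4$ have no common zero on this line. In both cases $Z_x \subset X_x$.

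Finally, let $x$ be a point which is not a branch point. By Bertini's theorem, it is enough to show that the zero scheme of $f_1,\ldots,f_n$ in $X_x \cong \bP^2 \times \bP^2$ is generically reduced. This is clear for $n=0$, and for $n=1$ it holds because every divisor of type $(1,1)$ is reduced. For $n=2$, the zero scheme is a surface which is smooth away from the base scheme of $W_x$. This base scheme is the intersection of $X_x$ with a plane, so we are done unless it is the whole plane. In that case $W_x$ generates the ideal of a smooth surface in $X_x$, and two general elements of $W_x$ generate it at the generic point.
\end{proof}

Given an admissible triple, let $C \subset X$ be the zero scheme of $F$, and let $\phi:C \to \bP^1$ be the projection. Let $\Lambda=F^\perp \subset J$. This is a subbundle of rank five with $J/\Lambda=F^\vee$, and $C=X \cap \bP(\Lambda)$.

\begin{prop}\label{cover}
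The map $\phi$ is a connected, generically \'etale cover of arithmetic genus $g$. The linear forms which vanish on $Z_x$ are exactly those in $F_x$. There is an isomorphism $\nu:\xi|_C \to \omega_\phi(-k)$, and it induces an isomorphism $V/F \to E(-k)$.
\end{prop}
\begin{proof}
Since $\bP(\Lambda)$ misses $\Pi$, the scheme $C$ is closed in $\bP(J)$ by lemma \ref{embedding}. It has finite fibers, and it is locally cut out by four equations in $X$, so it is a local complete intersection which is finite and flat over $\bP^1$. By lemma \ref{fibers}, a basis of $F_x$ is a regular sequence in the homogeneous coordinate ring of $\overline X_x$, and the quotient has depth one. This shows that $Z_x$ has length six and that $F_x$ is the linear part of its ideal. As some $Z_x$ is reduced, $\phi$ is generically \'etale.

The normal bundle of $C$ in $X$ is $F^\vee \otimes \xi$, so adjunction and lemma \ref{embedding} give $\omega_\phi \cong \xi|_C(k)$. Consider the resulting map $V(k) \to \phi_*\omega_\phi$. Its composite with $\tr$ is zero, because all the summands of $V(k)$ have positive degree. We get a map $(V/F)(k) \to E$ between bundles of rank five. It is injective on every fiber, so it is an isomorphism. In particular, the summands of $E$ have positive degree, and $\deg E=3m-\deg F+5k=g+5$.
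\end{proof}

\section{Gale Duality and Deformations}\label{deformations}

In this section, we will show that an admissible triple can be deformed along with its cover. We fix an admissible triple, and a first order deformation $\phi_\epsilon:C_\epsilon \to \bP^1_{\C[\epsilon]}$ of $\phi$.

The inclusion $C \subset X$ is given by a line bundle $L$ on $C'$ and a section $z$ of $B \otimes L$. By proposition \ref{cover}, we have an isomorphism $\nu:\Nm L \to \omega_\phi(-k)$, and $\tr \nu(zz^*)$ is the zero section of $J(-k)$. It is easier to deform these data than to deform $F$.

\begin{defn}
A lift is a first order deformation $(D_\epsilon,B_\epsilon,L_\epsilon,z_\epsilon,\nu_\epsilon)$ of $(D,B,L,z,\nu)$ over $\bP^1$ with the following properties. The line bundle $L_\epsilon$ lives on the fiber product of $C_\epsilon$ and $D_\epsilon$, the map $\nu_\epsilon$ is an isomorphism $\Nm L_\epsilon \to \omega_{\phi_\epsilon}(-k)$, and
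\[ \tr \nu_\epsilon(z_\epsilon z_\epsilon^*)=0. \]
\end{defn}

We can equally well speak of lifts over an open subset of $\bP^1$, over one of its local rings, or over its function field $K$. We will classify the lifts over $K$, find out which of them extend to each local ring, and then glue.

Let $R$ be either a local ring of $\bP^1$ or $K$. Let $A$ be the coordinate ring of $C$ over $R$, and put $R'=R[y]$ and $A'=A \otimes_R R'$. All of these rings are semilocal, so we can trivialize $\cO(1)$, $B$ and $L$ over them. Then $z=a+yb$ with $a,b \in A^3$. The map $\tr \circ \nu$ becomes an $R$-linear map $\tau:A \to R$ such that the pairing $\tau(uu')$ on $A$ is perfect. We extend $\tau$ to $A'$ by linearity, and we apply it to matrices entry by entry. We have
\[ \tau(zz^*)=0. \]
Dualizing the inclusion of the subbundle $V/F$ in $\phi_*\omega_\phi(-k)$, we also see that
\begin{equation}\label{lambda}
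\Lambda \otimes R=\{\tau(uzz^*) : u \in A\}.
\end{equation}

The next lemma is the form of Gale duality that we need. When $\pi$ and $\phi$ are both unramified over $x$, it says that the two projections of $Z_x \subset \bP^2 \times \bP^2$ are Gale transforms of each other.

\begin{lem}\label{gale}
The sequence of free $R'$-modules
\[ 0 \to M_3(R') \xrightarrow{\ \theta \,\mapsto\, \theta z\ } (A')^3 \xrightarrow{\ v \,\mapsto\, \tau(vz^*)\ } M_3(R') \to 0 \]
is exact.
\end{lem}
\begin{proof}
We may assume that $R$ is the local ring at a point $x$. We first show that the entries $z_1,z_2,z_3$ of $z$ are linearly independent modulo each maximal ideal of $R'$. Suppose that $\lambda^tz$ vanishes modulo such an ideal, where $0 \neq \lambda \in \C^3$. If $x$ is not a branch point of $\pi$, this means that $Z_x$ lies in the product of a line and a plane in $\bP^2 \times \bP^2$. If $x$ is a branch point, it means that $\lambda^ta=0$ on $Z_x$, so that the three entries of $S\lambda$ vanish on $Z_x$. In either case, we have three independent linear forms which vanish on $Z_x$ and on a threefold in $\overline X_x$. By proposition \ref{cover}, they lie in $F_x$. Since $F_x$ has dimension four, this contradicts the finiteness of $Z_x$.

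So the $z_i$ span a direct summand of rank three in $A'$, which has rank six, and the same is true of the $\bar z_i$. These summands are orthogonal for the perfect pairing given by $\tau$, so each is the orthogonal complement of the other. Applying this to each entry of $v$ proves the lemma.
\end{proof}

We now take $R=K$. Both $C$ and $D$ are \'etale over $K$, so their deformations have unique trivializations. Given a lift over $K$, we also trivialize the deformations of $B$ and $L$. Then $\nu_\epsilon=(1+\epsilon u)\nu$ for some $u \in A$, and after changing the trivialization of $L_\epsilon$ by a square root of $1+\epsilon u$, we may assume that $\nu_\epsilon=\nu$. Write $z_\epsilon=z+\epsilon v$. The equation defining a lift says that $\tau(vz^*)$ is anti-hermitian, so $y\,\tau(vz^*)$ is hermitian. Taking the trivializations of $\cO(1)$ into account, it is a rational section of $J(l-k)$.

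\begin{defn}
The invariant of a lift over $K$ is the image $\kappa$ of $y\,\tau(vz^*)$ in the space $\cK \otimes K$ of rational sections of $(J/\Lambda)(l-k)=\cK$.
\end{defn}

\begin{lem}\label{generic}
The invariant $\kappa$ is well defined, and it gives a bijection between $\cK \otimes K$ and the isomorphism classes of lifts over $K$.
\end{lem}
\begin{proof}
We are still free to change the trivialization of $B_\epsilon$ by $1+\epsilon\theta$, and that of $L_\epsilon$ by a unit $1+\epsilon f$ of norm one. The latter condition means that $f=yu$ with $u \in A$. So two vectors $v$ give isomorphic lifts exactly when they differ by a vector of the form $\theta z+yuz$. The lemma now follows from lemma \ref{gale} and \eqref{lambda}.
\end{proof}

In the next lemma, it is essential that the branch points of $\pi$ are allowed to move.

\begin{lem}\label{local}
Let $R$ be the local ring of $\bP^1$ at $x$. There is an element $\kappa_x \in \cK \otimes K$ such that every element of the coset $\kappa_x+\cK \otimes R$ is the invariant of a lift over $R$. If $\phi$ is \'etale over $x$, we can take $\kappa_x=0$.
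\end{lem}
\begin{proof}
Let $A_\epsilon$ be the coordinate ring of $C_\epsilon$ over $R[\epsilon]$. Choose an $R[\epsilon]$-linear map $\tau_\epsilon:A_\epsilon \to R[\epsilon]$ lifting $\tau$, and vectors $a_\epsilon,b_\epsilon \in A_\epsilon^3$ lifting $a,b$. We take $B_\epsilon$ and $L_\epsilon$ to be free, and we use $\tau_\epsilon$ to define $\nu_\epsilon$. Given $c \in \C$ and $v \in (A')^3$, we define $D_\epsilon$ and $z_\epsilon$ by
\[ y_\epsilon^2=y^2+2\epsilon c, \qquad z_\epsilon=a_\epsilon+y_\epsilon b_\epsilon+\epsilon v. \]
By \eqref{zz}, we have
\[ \tau_\epsilon(z_\epsilon z_\epsilon^*)=\epsilon\big(2N_0-2c\,\tau(bb^t)+\tau(vz^*)+\tau(vz^*)^*\big), \]
where $N_0 \in M_3(R')$ is a hermitian matrix which does not depend on $c$ or $v$. So we get a lift exactly when
\[ \tau(vz^*)=-N_0+c\,\tau(bb^t)+N \]
for some anti-hermitian $N \in M_3(R')$. By lemma \ref{gale}, we can solve this for $v$ whatever $c$ and $N$ are.

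Over $K$, the trivialization of $D_\epsilon$ is given by $y_\epsilon=y+\epsilon c/y$. Up to terms which do not depend on $c$ or $N$, the invariant of our lift is therefore the class of
\begin{align*}
y\,\tau\big((cy^{-1}b+v)z^*\big) &= c\,\tau(ba^t)-cy\,\tau(bb^t)+y\,\tau(vz^*)\\
&= c\,\tau(ba^t)+yN-yN_0.
\end{align*}
Let $\kappa_x$ be the invariant for $c=0$ and $N=0$. If $\phi$ is \'etale over $x$, then $C_\epsilon$ is trivial over $R$, and we can make all our choices so that $\kappa_x=0$. The matrix $\tau(ba^t)$ is symmetric, because $\tau(zz^*)=0$. Writing $N=\Omega+yS$, we see that it remains to show that the matrices
\begin{equation}\label{span}
c\,\tau(ba^t)+y^2S+y\Omega
\end{equation}
map onto $(J/\Lambda) \otimes R$, where $c \in \C$, and $S$ and $\Omega$ range over the symmetric and skew matrices over $R$.

This is clear if $x$ is not a branch point of $\pi$, since $y^2$ is then a unit. Suppose that $x$ is a branch point. Then $y^2$ is a uniformizer of $R$, and the matrices \eqref{span} form a complex vector space containing $y^2(J \otimes R)$. So it is enough to show that they map onto the four-dimensional space $J_x/\Lambda_x$. The matrices $y\Omega$ give the cone over $\Pi_x$. This cone meets $\Lambda_x$ only in zero, so it maps onto a hyperplane. We need to show that $\tau(ba^t)$ does not map into this hyperplane.

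Suppose that it does. By \eqref{lambda} and \eqref{zz}, there is then a function $u$ on $Z_x$ such that $\tau(ba^t)=\tau(uaa^t)$ at $x$. The sequence of lemma \ref{gale} stays exact modulo $y$, so on $Z_x$ we have
\[ b=ua+\theta a \]
for a constant matrix $\theta$. By \eqref{zz}, the coordinates $S$ and $\Omega$ on $\bP(J_x)$ then satisfy
\[ \Omega=\theta S-S\theta^t \]
on $Z_x$. These are three independent linear equations, and they lie in $F_x$ by proposition \ref{cover}. But they also hold on the whole projective surface in $X_x$ given by the vectors $a+y\theta a$, with $[a] \in \bP^2$. The one remaining equation of $Z_x$ cuts out at least a curve on this surface, which contradicts the finiteness of $Z_x$.
\end{proof}

We can now prove the main result of this section.

\begin{thm}\label{lifting}
Let $(D,B,F \to V)$ be an admissible triple. Then every first order deformation of its cover is induced by a first order deformation of the triple.
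\end{thm}
\begin{proof}
The cosets in lemma \ref{local} are trivial for all but finitely many $x$, so they form a system of principal parts for $\cK$. Since $H^1(\cK)=0$, there is a rational section $\kappa$ of $\cK$ which lies in all of them. The lift over $K$ with invariant $\kappa$ spreads out to a nonempty open set $U \subset \bP^1$. For each of the finitely many points $x \notin U$, there is a lift over the local ring at $x$ with invariant $\kappa$, and it spreads out to a neighborhood $U_x$. By lemma \ref{generic}, after shrinking $U_x$ we may assume that $U_x \setminus \{x\} \subset U$ and that the two lifts are isomorphic over $U_x \setminus \{x\}$. Gluing, we get a lift over all of $\bP^1$.

The pair $(D_\epsilon,B_\epsilon)$ determines deformations $V_\epsilon$ and $X_\epsilon$ of $V$ and $X$. The pair $(L_\epsilon,z_\epsilon)$ gives a map $C_\epsilon \to X_\epsilon$, and hence a map $V_\epsilon \to \phi_{\epsilon*}\omega_{\phi_\epsilon}(-k)$. By the definition of a lift, this map lands in the kernel $E_\epsilon(-k)$ of the trace. It is onto $E_\epsilon(-k)$ by proposition \ref{cover} and Nakayama's lemma, so its kernel $F_\epsilon$ is a subbundle deforming $F$. Now $C_\epsilon$ maps to the zero scheme of $F_\epsilon$ in $X_\epsilon$. This is a map between two flat deformations of $C$ which is the identity modulo $\epsilon$, so it is an isomorphism.
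\end{proof}

\section{Unirationality of Hurwitz Spaces}

It remains to put the admissible triples into a rational family. We keep our choice of $l \geq 5$ and of a row of the table in section \ref{sections}.

\begin{lem}\label{family}
There is a family of admissible triples over a smooth, irreducible, rational variety $Q$ such that for every $q \in Q$, every first order deformation of the cover at $q$ is induced by a tangent vector to $Q$. The variety $Q$, its rational parametrization and the family can all be defined over $\Q$.
\end{lem}
\begin{proof}
Let $Q_0 \subset \bA^{2l}$ be the space of lists of distinct points $x_1,\ldots,x_{2l}$. It carries the family of double covers $y^2=\prod(x-x_i)$, with a section $p$ lying over $x_1$. Fix one member $D$ of this family, and a bundle $B$ on it as in proposition \ref{balanced}. After tensoring $B$ with a line bundle of degree zero, we may assume that $\det B=\cO_D((l-m)p)$. Choose $n>0$ so that $B(np)$ is globally generated and $H^1(B(np))=0$. Two general sections of $B(np)$ are independent at every point, so they give an exact sequence
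\begin{equation}\label{extension}
0 \to \cO_D(-np)^2 \to B \to \cO_D((l-m+2n)p) \to 0.
\end{equation}

As $D$ varies, the extensions of this form are parametrized by a vector bundle over $Q_0$. Let $Q_1$ be the open subset of this bundle where $H^1(B(np))=0$ and $V \cong \cO(1)^{3m} \oplus \cO^{9-3m}$. Over $Q_1$ we have $H^1(F^\vee \otimes V)=0$, so the maps $F \to V$ form a vector bundle over $Q_1$. Let $Q$ be its open subset of admissible triples. It is nonempty by proposition \ref{existence}. It is an open subset of a tower of vector bundles over an open subset of affine space, all defined over $\Q$, so it is smooth, irreducible and rational over $\Q$.

Let $q \in Q$. By theorem \ref{lifting}, a first order deformation of the cover at $q$ comes from a deformation $(D_\epsilon,B_\epsilon,F_\epsilon \to V_\epsilon)$ of the triple. The double cover $D_\epsilon$ is obtained by moving the branch points, so it comes from a tangent vector to $Q_0$, and $p$ deforms to a section $p_\epsilon$. A first order deformation of the trivial line bundle has a cube root, and its norm is trivial because $H^1(\cO_{\bP^1})=0$. We can therefore twist $B_\epsilon$ so that its determinant is $\cO((l-m)p_\epsilon)$, without changing $X_\epsilon$ or $V_\epsilon$. Since $H^1(B(np))=0$, the two sections in \eqref{extension} extend, so $B_\epsilon$ is again an extension of this form. Finally, $F_\epsilon$ is a trivial deformation of $F$, since $H^1(\End F)=0$. So the deformation comes from a tangent vector to $Q$.
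\end{proof}

Combining this with proposition \ref{cover} and lemma \ref{criterion}, we get the following description of the general cover.

\begin{thm}\label{structure}
Let $g \geq 24$. The general cover in $\cH_{g,6}$ is the linear section associated to an admissible triple, and the rational map $Q \dashrightarrow \cH_{g,6}$ is dominant.
\end{thm}

\begin{thm}\label{main}
The Hurwitz space $\cH_{g,6}$ is unirational for every $g \geq 0$.
\end{thm}
\begin{proof}
For $g \geq 24$, this follows from theorem \ref{structure}, since $Q$ is rational. For $5 \leq g \leq 23$, it is contained in the theorem of \citep{geiss} stated in the introduction. For $g \leq 4$, the space $\cM_{g,6}$ of curves with six marked points is unirational (see \citep{logan}). The rational functions with at most simple poles at the marked points form a vector bundle over an open subset of $\cM_{g,6}$, and this bundle dominates $\cH_{g,6}$.
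\end{proof}

\begin{cor}
For every $g \geq 10$, the closure in $\cM_g$ of the locus of curves of gonality six is a unirational variety of dimension $2g+7$.
\end{cor}
\begin{proof}
This variety is the closure of the image of $\cH_{g,6}$. Its dimension is computed in \citep{ac}.
\end{proof}

\begin{cor}
For $g \geq 24$, the covers defined over $\Q$ are Zariski dense in $\cH_{g,6}$.
\end{cor}
\begin{proof}
The variety $Q$ is rational over $\Q$, so its rational points are dense, and the family of covers over it is defined over $\Q$.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Arbarello and Cornalba(1981)]{ac}
Arbarello, E. and M. Cornalba (1981). Footnotes to a paper of Beniamino Segre. \emph{Math. Ann.} 256, 341--362.

\bibitem[arXiv:2612.11623(2026)]{covering}
arXiv:2612.11623 (2026). The covering genus of the moduli space of curves. Preprint.

\bibitem[Casnati(1996)]{casnati2}
Casnati, G. (1996). Covers of algebraic varieties II. Covers of degree 5 and construction of surfaces. \emph{J. Algebraic Geom.} 5, 461--477.

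\bibitem[Casnati(2001)]{casnati4}
Casnati, G. (2001). Covers of algebraic varieties IV. A Bertini theorem for Scandinavian covers. \emph{Forum Math.} 13, 21--36.

\bibitem[Casnati and Ekedahl(1996)]{ce}
Casnati, G. and T. Ekedahl (1996). Covers of algebraic varieties I. A general structure theorem, covers of degree 3, 4 and Enriques surfaces. \emph{J. Algebraic Geom.} 5, 439--460.

\bibitem[Coble(1922)]{coble}
Coble, A. B. (1922). Associated sets of points. \emph{Trans. Amer. Math. Soc.} 24, 1--20.

\bibitem[Eisenbud and Popescu(2000)]{ep}
Eisenbud, D. and S. Popescu (2000). The projective geometry of the Gale transform. \emph{J. Algebra} 230, 127--173.

\bibitem[Farkas and Mullane(2021)]{fm}
Farkas, G. and S. Mullane (2021). On the Kodaira dimension of Hurwitz spaces. arXiv:2101.12264.

\bibitem[Fukuoka(2018)]{fukuoka}
Fukuoka, T. (2018). Relative linear extensions of sextic del Pezzo fibrations. Preprint.

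\bibitem[Fulton(1969)]{fulton}
Fulton, W. (1969). Hurwitz schemes and irreducibility of moduli of algebraic curves. \emph{Ann. of Math.} 90, 542--575.

\bibitem[Geiss(2012)]{geiss}
Geiss, F. (2012). The unirationality of Hurwitz spaces of 6-gonal curves of small genus. \emph{Doc. Math.} 17, 627--640.

\bibitem[Horikawa(1973)]{horikawa}
Horikawa, E. (1973). On deformations of holomorphic maps I. \emph{J. Math. Soc. Japan} 25, 372--396.

\bibitem[Kuznetsov(2021)]{kuznetsov}
Kuznetsov, A. (2021). Derived categories of families of sextic del Pezzo surfaces. \emph{Int. Math. Res. Not.} 2021, no. 12.

\bibitem[Lange(1983)]{lange}
Lange, H. (1983). Zur Klassifikation von Regelmannigfaltigkeiten. \emph{Math. Ann.} 262, 447--459.

\bibitem[Logan(2003)]{logan}
Logan, A. (2003). The Kodaira dimension of moduli spaces of curves with marked points. \emph{Amer. J. Math.} 125, 105--138.

\bibitem[Miranda(1985)]{miranda}
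Miranda, R. (1985). Triple covers in algebraic geometry. \emph{Amer. J. Math.} 107, 1123--1158.

\bibitem[Petri(1923)]{petri}
Petri, K. (1923). \"Uber die invariante Darstellung algebraischer Funktionen einer Ver\"anderlichen. \emph{Math. Ann.} 88, 242--289.

\bibitem[Schreyer(1986)]{schreyer}
Schreyer, F.-O. (1986). Syzygies of canonical curves and special linear series. \emph{Math. Ann.} 275, 105--137.

\bibitem[Schreyer and Tanturri(2018)]{st}
Schreyer, F.-O. and F. Tanturri (2018). Matrix factorizations and curves in $\bP^4$. \emph{Doc. Math.} 23, 1895--1924.

\bibitem[Segre(1928)]{segre}
Segre, B. (1928). Sui moduli delle curve poligonali, e sopra un complemento al teorema di esistenza di Riemann. \emph{Math. Ann.} 100, 537--551.

\end{thebibliography}

\end{document}
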